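\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\wt}{\widetilde}
\newcommand{\rat}{\dashrightarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
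\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{\'Etale correspondences without a core in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Mochizuki's theorem on \'etale correspondences of curves to smooth projective varieties of any dimension. If $\kappa(X)\ge 0$ and no nonconstant rational function is invariant under the \'etale correspondences of $X$, then the Iitaka fibration of a finite \'etale cover is a smooth morphism onto a Shimura variety, and its relative Albanese variety is a Kuga variety. When $K_X$ is semiample we obtain a complete classification. In negative Kodaira dimension, we show that every linear representation of the fundamental group virtually comes from a Kuga variety.
\end{abstract}

\maketitle
\tableofcontents

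\section{Introduction}

Two hyperbolic curves which have a common finite \'etale cover, but no compatible common quotient, are Shimura curves. Mochizuki \cite{Moc98} deduced this from the arithmeticity criterion of Margulis \cite{Mar91}; see \cite{Kri18} for this formulation. The idea that arithmetic varieties should be recognizable from the symmetries of their towers of covers goes back to Piatetski-Shapiro and Shafarevich \cite{PSS66}. We consider the corresponding classification problem in higher dimensions.

An \emph{\'etale correspondence} of a smooth projective variety $X$ is a pair of finite \'etale maps $p,q:X_1\to X$. We say that $X$ \emph{has no core} if the only $u\in\CC(X)$ with $p^*u=q^*u$ for every \'etale correspondence are the constants. This holds if one correspondence has a Zariski dense orbit. It also holds if there are finite \'etale maps $X\leftarrow X_1\to Y$ with $\CC(X)\cap\CC(Y)=\CC$, as one sees from the components of $X_1\times_Y X_1$.

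When $K_X$ is ample, the splitting theorem of Nadel \cite{Nad90} and Frankel \cite{Fra95}, combined with the criterion of Margulis, shows that a variety without a core is an arithmetic quotient of a bounded symmetric domain. As far as we know, no classification was available beyond this case. There is a substantial theory for correspondences which are graphs of endomorphisms \cite{NZ09}, but these act with finite order on the base of the Iitaka fibration, whereas general correspondences can have dense orbits there. A second difficulty is that isogenies and automorphisms of positive entropy preserve no metric on the universal cover.

In this paper a \emph{Shimura variety} is a quotient $\Sigma=\Gamma\backslash D$ of a bounded symmetric domain by a torsion-free cocompact arithmetic lattice. A \emph{Kuga variety} is an abelian scheme $\cK\to\Sigma$ whose period map, from $D$ to Siegel space, is totally geodesic. The base and the fibers are allowed to be points. Our first result needs no hypothesis from the minimal model program and none on the fundamental group.

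\begin{Lthm}[= Theorem~\ref{thm:main}]\label{intro:main}
Let $X$ be a smooth projective variety without a core, and assume $\kappa(X)\ge0$. Then a finite \'etale cover $X'$ of $X$ admits surjective morphisms with connected fibers
\[ X'\xrightarrow{\ a\ }\cK\longrightarrow\Sigma \]
where $\cK\to\Sigma$ is a Kuga variety. The composition is smooth, it is the Iitaka fibration of $X'$, and $a$ is its relative Albanese map.
\end{Lthm}

In particular, the canonical model of $X'$ is a Shimura variety of dimension $\kappa(X)$. For good minimal manifolds we can determine the fibers of $a$ as well, and this solves the classification problem.

\begin{Lthm}[= Theorem~\ref{thm:minimal}]\label{intro:minimal}
Let $X$ be a smooth projective variety with $K_X$ semiample. Then $X$ has no core if and only if a finite \'etale cover of $X$ is isomorphic to $\cK\times Z$, where $\cK$ is a Kuga variety and $Z$ is a simply connected smooth projective variety with $K_Z\sim0$ and $\CC(Z)^{\Aut(Z)}=\CC$.
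\end{Lthm}

\begin{example}
A projective K3 surface with an automorphism of positive entropy can serve as $Z$. The semiampleness hypothesis cannot be dropped. For an elliptic curve $E$, the blowup of $E\times E$ at the origin has no core, because $\mathrm{SL}_2(\ZZ)$ acts on it, but none of its \'etale covers is minimal.
\end{example}

Without any assumption on $\kappa(X)$, we describe the part of $X$ which is seen by linear representations.

\begin{Lthm}[= Theorem~\ref{thm:linear}]\label{intro:linear}
Let $X$ be a smooth projective variety without a core. Then a finite \'etale cover $X'$ admits a surjective morphism with connected fibers $a:X'\to\cK$ to a Kuga variety $\cK\to\Sigma$ such that $X'\to\Sigma$ is smooth and every representation $\pi_1(X')\to\GL_N(\CC)$ factors through $a_*$ on a subgroup of finite index. If $X$ has a generically large linear representation, then $a$ is birational.
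\end{Lthm}

We do not classify the fibers of $a$ in Theorems~\ref{intro:main} and~\ref{intro:linear}.

The proofs rest on a splitting theorem for the singular, and possibly rational, base of the Iitaka fibration (Theorem~\ref{thm:splitting}). Its outline is that of Nadel and Frankel: semisimplicity comes from stability, and the splitting from a harmonic map (compare also \cite{FW08}). In place of an ample canonical bundle we use two objects which the correspondences do preserve, namely the canonical measure of Song and Tian \cite{ST12} and the complement of the discriminant. The latter has log general type by a theorem of Park \cite{Par22}. For Theorem~\ref{intro:minimal} we also use Church's decomposition of a family of Calabi--Yau varieties over an abelian scheme \cite{Chu24}.

\medskip
\textbf{Conventions.} All varieties are complex and irreducible, and covers are connected. We write $\wt X$ for the universal cover and keep the same notation for bundles, metrics and measures pulled back to it. The group $\Comm(X)\subset\Aut(\wt X)$ consists of those $\lambda$ for which $\lambda\pi_1(X)\lambda^{-1}$ is commensurable with $\pi_1(X)$. Its elements are the lifts of isomorphisms $X_1\cong X_2$ between finite \'etale covers of $X$. Thus $X$ has no core exactly when every $\Comm(X)$-invariant meromorphic function on $\wt X$ is constant, and this property is unchanged by finite \'etale covers. We use without further comment that resolving a klt pair does not change the fundamental group \cite{Tak03}.

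\section{Splitting off the Locally Symmetric Part}

Throughout this section $S$ is a projective variety with a $\QQ$-divisor $\Delta\ge 0$ such that $(S,\Delta)$ is klt, and $\Gamma=\pi_1(S)$. We are given
\begin{enumerate}
\item an ample line bundle $L$ with a Hermitian metric $h$ whose local weights are bounded;
\item a finite measure $\mu$ which dominates a positive continuous volume form on some dense Zariski open set;
\item a smooth dense Zariski open set $V\subset S$ of log general type, with preimage $\wt V\subset\wt S$.
\end{enumerate}

\begin{theorem}\label{thm:splitting}
Let $\Lambda\subset\Aut(\wt S)$ be a subgroup which contains and commensurates $\Gamma$. Assume that every element of $\Lambda$ preserves $\wt V$ and $\mu$, and has a lift to $L$ which multiplies $h$ by a constant. Then there is an isomorphism $\wt S\cong D\times\wt F$, with $D$ a bounded symmetric domain, such that
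\begin{enumerate}
\item[(a)] the closure $G$ of $\Lambda$ is a Lie group with identity component $G^0=\Aut(D)^0$;
\item[(b)] the isomorphism identifies a finite \'etale cover of $S$ with a product $\Sigma\times F$, where $\Sigma$ is a Shimura variety;
\item[(c)] $\CC(F)$ is a finite extension of the field of $\Lambda$-invariant meromorphic functions on $\wt S$.
\end{enumerate}
\end{theorem}

\subsection{The Closure Is a Lie Group}

\begin{lemma}\label{lem:lie}
The closure $G$ of $\Lambda$ in the compact-open topology is a Lie group acting properly on $\wt S$, and $\Gamma$ is a cocompact lattice in $G$. On $\wt V$ there is a $G$-invariant smooth closed $(1,1)$-form $\omega$ which is positive on a dense open set.
\end{lemma}

\begin{proof}
Let $\cH$ be the space of holomorphic sections $\sigma$ of $L^k$ on $\wt S$ with $\int|\sigma|_h^2\,d\mu<\infty$. The given lifts of elements of $\Lambda$ act on $\cH$ by similitudes. Fix a compact set $C$ with $\Gamma C=\wt S$. The squared norm of $\cH$ is equivalent to
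\begin{equation}\label{eq:norm}
\sum_{\gamma\in\Gamma}\ \sup_{\gamma C}|\sigma|_h^2 .
\end{equation}
One inequality holds because $\mu$ is finite. For the other, pass to a resolution on which the complement of the open set in (2) has simple normal crossings, and apply Cauchy's formula on coordinate tori avoiding this divisor. In particular, we get the same space $\cH$ if we replace $\mu$ by the measure $dv$ attached to a smooth metric on $K_S+\Delta$, which is finite since the pair is klt.

We claim that for $k\gg0$ and any $x\ne y$ in $\wt S$, some $\sigma\in\cH$ has $\sigma(x)\neq0$ and $\sigma(y)=0$. Let $h_0$ be a smooth metric on $L$ whose curvature $\omega_0$ is a K\"ahler form. Cutting off $\log|z-z(x)|^2$ in local embeddings of $\wt S$ gives compactly supported functions $\psi_x\le0$ with $dd^c\psi_x\ge-c\,\omega_0$. Since $S$ is compact, $c$ can be chosen independently of $x$. On a log resolution the density of $dv$ vanishes to bounded order, so there is an $N$, also independent of $x$, such that $e^{-N\psi_x}dv$ has infinite mass near $x$.

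Put $\psi=N(\psi_x+\psi_y)$. For $k$ large, independently of $x$ and $y$, the metric on $L^k\otimes K_S^{-1}$ defined by $h_0^ke^{-\psi}$ and $dv$ has curvature at least $\omega_0$. Remove from $\wt S$ the singular locus, the support of $\Delta$, and the orbits $\Gamma x$ and $\Gamma y$. What remains covers a smooth quasi-projective variety, so it carries a complete K\"ahler metric. Choose a smooth compactly supported section $s$ of $L^k$ which is holomorphic and nonzero near $x$ and vanishes near $y$. The $L^2$ estimate for $(\dim S,1)$-forms on such a manifold \cite{Dem82} gives $u$ with
\[ \bar\partial u=\bar\partial s,\qquad \int|u|^2_{h_0}e^{-\psi}\,dv<\infty . \]
The section $\sigma=s-u$ extends over the smooth locus because it is locally $L^2$, and then over $\wt S$ by normality. The estimate forces $u(x)=u(y)=0$. This proves the claim.

Evaluation therefore defines an injective holomorphic map $\Phi:\wt S\to\mathbb P(\cH^\vee)$. It is a homeomorphism onto its image. Indeed, the norms of the evaluation functionals are bounded below by cocompactness. If $y_j$ leaves every compact set, then by \eqref{eq:norm} the normalized evaluations at $y_j$ tend weakly to zero, so $\Phi(y_j)$ does not converge.

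The Fubini--Study distance now gives a $\Lambda$-invariant distance inducing the topology of $\wt S$. The isometry group of a connected locally compact metric space is locally compact and acts properly \cite[Chapter~I, \S4]{KN63}. Hence $G$ is a locally compact group of biholomorphisms acting properly, and it preserves $\wt V$. A locally compact group acting effectively by diffeomorphisms on a connected manifold is a Lie group \cite[Chapter~V]{MZ55}, so $G$ is a Lie group. Properness and compactness of $S$ show that $\Gamma$ is a cocompact lattice. Finally, take for $\omega$ the pullback of the Fubini--Study form.
\end{proof}

\subsection{Semisimplicity}

Let $Y\to S$ be a log resolution of $(S,S\setminus V)$ which is an isomorphism over $V$ and is functorial for smooth morphisms of analytic spaces \cite{Wlo09}. Put $B=Y\setminus V$. By functoriality $\Lambda$ acts on $\wt Y$, and the local flows of elements of $\fg=\operatorname{Lie}G$ lift to $\wt Y$ and preserve $B$. Thus $\fg$ consists of sections of $T_Y(-\log B)$ over $\wt Y$.

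\begin{lemma}\label{lem:vanishing}
If $\mathcal U$ is a unitary flat bundle on $Y$ and $r\ge1$, then every morphism $\mathcal U\to\bigwedge^rT_Y(-\log B)$ is zero.
\end{lemma}

\begin{proof}
Choose $N$ such that $K_Y+(1-\frac1N)B$ is big, and let $(Y_c,B_c)$ be the canonical model of this klt pair \cite{BCHM10}. Guenancia and Taji \cite{GT22} proved that the orbifold tangent sheaf of a log canonical pair with ample log canonical divisor is semistable with respect to that divisor. In our case this is a sheaf of negative slope on a finite cover of $Y_c$. Away from codimension two it contains the pullback of $T_Y(-\log B)$, since $Y\rat Y_c$ extracts no divisor. On a general complete intersection curve of high degree, its exterior powers are semistable of negative degree, whereas $\mathcal U$ is semistable of degree zero. So the morphism vanishes along a covering family of curves.
\end{proof}

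The next lemma is a logarithmic version of Nadel's theorem \cite{Nad90}.

\begin{lemma}\label{lem:semisimple}
The group $G^0$ is semisimple without compact factors.
\end{lemma}

\begin{proof}
We first show that $G$ has no nontrivial closed normal subgroup $A$ which is either a compact torus, or a vector group in which $\Gamma\cap A$ is a lattice. In both cases $\Gamma$ preserves a lattice in $\fa=\operatorname{Lie}A$, so it acts on $\det\fa$ by $\pm1$. Moreover $A$ acts freely on a dense open subset of $\wt V$. For a torus this follows from effectiveness, and for a vector group from properness.

Since the elements of $\fa$ commute and preserve $\omega$, the function $\omega(v,w)$ is constant for $v,w\in\fa$. This gives a $\Gamma$-invariant alternating form on $\fa$. Let $\fa_0$ be its kernel. As $\Gamma$ acts symplectically on $\fa/\fa_0$, it acts on $\det\fa_0$ by $\pm1$. Suppose $\fa_0\neq0$, and let $v_1,\dots,v_r$ be a basis. At a general point these vectors span an isotropic, hence totally real, subspace. Then $v_1\wedge\dots\wedge v_r$ is a nonzero holomorphic polyvector, contrary to Lemma~\ref{lem:vanishing}.

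So the form is nondegenerate, and its inverse is a $\Gamma$-invariant element of $\bigwedge^2\fa$. By Lemma~\ref{lem:vanishing} the associated holomorphic bivector vanishes. Hence the evaluation map $\fa_\CC\to T^{1,0}_x\wt V$ has rank at most $\frac12\dim_\RR\fa$ at every point. It follows that the free orbits of $A$ are complex submanifolds. Their images in $V$ are images of compact complex tori and fill a dense open set. This is impossible because $V$ has log general type.

Now let $C$ be the largest compact connected normal subgroup of $G^0$. The Killing form of its derived algebra is definite and $\Gamma$-invariant, so this algebra is zero by Lemma~\ref{lem:vanishing}. Thus $C$ is a torus, and $C=1$ by the above. The nilradical $N$ of $G^0$ is therefore simply connected. A lattice in a connected Lie group with no nontrivial compact connected normal subgroup meets the nilradical in a lattice (Mostow; see \cite{Gen15}), and then it also meets the center of the nilradical in a lattice \cite[Chapter~II]{Rag72}. Applying this to $\Gamma\cap G^0$, we see that the center of $N$ is trivial. Hence $N=1$.
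\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:splitting}]
Let $D$ be the symmetric space of $\fg$, on which $G$ acts through $\Ad$. The group $\Ad(\Gamma\cap G^0)$ is a Zariski dense cocompact lattice in $\Ad(G^0)$, and its normalizer is discrete \cite[Chapter~V]{Rag72}. So $\Ad(\Gamma)$ is discrete. Replacing $S$ by a finite \'etale cover, we may assume that $\Ad(\Gamma)$ is a torsion-free lattice in $\Ad(G^0)$.

\emph{Step 1: an equivariant map.} A Zariski dense representation of the fundamental group of a compact manifold in $\Ad(G^0)$ has a unique equivariant harmonic map \cite{Cor88}. Let $\phi:\wt Y\to D$ be this map. Since $Y$ is K\"ahler, $\phi$ is pluriharmonic, and $\partial\phi(T^{1,0}_x)$ is an abelian subspace of $\fp_\CC$, where $\fg=\fk\oplus\fp$ is the Cartan decomposition at $\phi(x)$ \cite{Sam86}. For $\lambda\in\Lambda$, the map $\lambda^{-1}\circ\phi\circ\lambda$ is pluriharmonic and equivariant under a subgroup of finite index in $\Gamma$. By uniqueness it equals $\phi$. Convex functions on $D$ pull back to plurisubharmonic functions, so $\phi$ is constant on the fibers of $\wt Y\to\wt S$. We obtain a continuous $G$-equivariant map $\phi:\wt S\to D$. It is a submersion on $\wt V$ because $G^0$ is transitive on $D$.

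\emph{Step 2: $\phi$ is holomorphic.} Consider the component $\phi_i$ belonging to a simple factor $\fg_i$. The abelian subspace $\partial\phi_i(T^{1,0}_x)$ and its conjugate span $\fp_{i,\CC}$. By Carlson and Toledo \cite{CT89}, an abelian subspace of $\fp_{i,\CC}$ has dimension at most $\frac12\dim\fp_i$; if equality holds and $\fg_i\neq\mathfrak{sl}_2(\RR)$, then $\fg_i$ is of Hermitian type and the subspace is $\fp_i^+$ or $\fp_i^-$. For such factors, $\phi_i$ is holomorphic on $\wt V$ for one of the two invariant complex structures.

If $\fg_i=\mathfrak{sl}_2(\RR)$, then $\partial\phi_i$ has rank one, and we need its image to be isotropic for the complexified metric. Otherwise, on some open set $\partial\phi_i=\alpha\otimes s$ with $\langle s,s\rangle=1$. The symmetric differential $\alpha^2=\langle\partial\phi_i,\partial\phi_i\rangle$ is holomorphic and $G^0$-invariant. Pairing the identity $\partial_\nabla\partial\phi_i=0$ with $s$ shows that $\alpha$ is closed. So $\alpha(v)$ is constant for $v\in\fg$, and $\alpha$ vanishes on $[\fg,\fg]=\fg$. Then $d\phi_i$ kills the orbit directions, contradicting equivariance. Thus $D$ is Hermitian, and $\phi$ is holomorphic on $\wt S$ by normality.

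\emph{Step 3: the splitting.} Let $o\in D$ be general and put $\wt F=\phi^{-1}(o)$. The Cartan decomposition gives a homeomorphism $\fp\times\wt F\to\wt S$, so $\wt F$ is connected and simply connected. With $\Gamma_1=\ker(\Ad|_\Gamma)$, the quotient $F=\Gamma_1\backslash\wt F$ is a general fiber of $S\to\Ad(\Gamma)\backslash D$. It is normal and projective. By easy addition $F\cap V$ has log general type, and so it has finitely many automorphisms \cite[Chapter~11]{Iit82}. The stabilizer of $o$ in $G^0$ is connected and commutes with $\Gamma_1$. It therefore acts trivially on $F$, and hence on $\wt F$. We get a homeomorphism
\[ \Psi:D\times\wt F\longrightarrow\wt S,\qquad (g\,o,y)\longmapsto g\,y . \]
For $y\in\wt F\cap\wt V$ we have $T_y\wt S=\fp\oplus T_y\wt F$. The algebra $\fk$ acts complex linearly, and its action on the second summand is trivial. So $\fp=\fk\cdot T_y\wt S$ is a complex subspace, and the $G^0$-orbits in $\wt V$ are holomorphic sections of $\phi$. Hence $\Psi$ is holomorphic in each variable on $D\times(\wt F\cap\wt V)$, and it is an isomorphism by normality. This proves (a).

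The group $\Gamma_0=\Gamma\cap G^0$ acts freely and cocompactly on $D$, so $\Gamma_0\times\Gamma_1$ has finite index in $\Gamma$. The commensurator of $\Gamma_0$ contains the dense subgroup $\Lambda\cap G^0$. An irreducible lattice with dense commensurator is arithmetic \cite[Chapter~IX]{Mar91}. Applying this to the irreducible factors of $\Gamma_0$ gives (b).

Finally, a $\Lambda$-invariant meromorphic function is $G$-invariant, so it belongs to $\CC(F)$. Conversely $\CC(F)$ is fixed by $G^0\Gamma_1$, which is open and cocompact in $G$ and thus has finite index. Taking symmetric functions of translates proves (c).
\end{proof}

\section{The Canonical Model and Abelian Schemes}

In this section we verify the hypotheses of Theorem~\ref{thm:splitting} for the base of the Iitaka fibration. We then characterize Kuga varieties among abelian schemes over a Shimura variety.

\subsection{The Canonical Model}

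An \'etale cover of the total space of a fibration may induce a ramified cover of the base. The following lemma, whose idea is due to Koll\'ar \cite[\S4]{Kol93}, removes this ramification once and for all. Call a finite extension of function fields \emph{unramified} if it comes from an \'etale cover of a smooth projective model.

\begin{lemma}\label{lem:tower}
Let $X\rat Y$ be a dominant map of smooth projective varieties with $\CC(Y)$ algebraically closed in $\CC(X)$. For a finite \'etale cover $X_1\to X$, let $E(X_1)$ be the algebraic closure of $\CC(Y)$ in $\CC(X_1)$. There is a finite \'etale cover $X'\to X$ such that $E(X_1)/E(X')$ is unramified for every finite \'etale cover $X_1\to X'$.
\end{lemma}

\begin{proof}
We may assume that $X\to Y$ is a morphism, smooth outside a simple normal crossing divisor $\sum B_i\subset Y$. The union of the fields $E(X_1)$ is Galois over $\CC(Y)$. Its group $Q$ is a quotient of the profinite completions of both $\pi_1(X)$ and $\pi_1(Y\setminus\bigcup B_i)$. If a divisor of $X$ dominates $B_i$ with multiplicity $m_i$, then the $m_i$-th power of a loop around $B_i$ lifts to a loop which is trivial in $X$. So this loop has finite order in $Q$.

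The local fundamental groups of $Y\setminus\bigcup B_i$ are generated by commuting loops of this kind. Their images in $Q$ are thus finite, and they fall into finitely many conjugacy classes. Choose an open normal subgroup of $Q$ meeting all of them trivially, and let $X'$ be the corresponding cover. The normalization of $Y$ in any $E(X_1)$ is then \'etale over its normalization in $E(X')$.
\end{proof}

\begin{theorem}\label{thm:canonical}
Let $X$ be a smooth projective variety with $\kappa(X)\ge0$. After replacing $X$ by a finite \'etale cover, $\Comm(X)$ acts on the universal cover of $S=\Proj\bigoplus_kH^0(X,kK_X)$, and its image $\Lambda$ satisfies the hypotheses of Theorem~\ref{thm:splitting}. One can take for $V$ the set of smooth points of $S$ over which a suitable resolution $f:X^+\to S$ of the Iitaka fibration is smooth.
\end{theorem}

\begin{proof}
Replace $X$ by the cover which Lemma~\ref{lem:tower} attaches to the Iitaka fibration. By \cite{FM00} and \cite{BCHM10} the canonical ring is finitely generated, and $S$ is the canonical model of a klt pair. In particular $(S,\Delta)$ is klt for some $\Delta$. Choose $m$ such that $\bigoplus_kH^0(X,kmK_X)$ is generated in degree one. Let $L=\mathcal O_S(1)$ and let $\mathfrak b$ be the base ideal of $|mK_X|$.

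Let $X_1\to X$ be a finite \'etale cover. A section of $kmK_{X_1}$ satisfies its characteristic equation, whose $j$-th coefficient is a section of $jkmK_X$ and so vanishes along $\mathfrak b^{jk}$. Hence the integral closure of the base ideal of $|mK_{X_1}|$ is the pullback of the integral closure $\overline{\mathfrak b}$. Let $X^+\to X$ be a functorial principalization of $\overline{\mathfrak b}$, let $f:X^+\to S$ be the resulting morphism, and put $X_1^+=X_1\times_XX^+$. If $X_1^+\to S_1\to S$ is the Stein factorization, the same integrality gives
\[ H^0(X_1,kmK_{X_1})=H^0(S_1,L^k). \]
By our choice of $X$, and since $S$ has the same fundamental group as its resolution, $S_1\to S$ is \'etale. An isomorphism $X_1\cong X_2$ of covers therefore induces compatible isomorphisms $X_1^+\cong X_2^+$ and $(S_1,L)\cong(S_2,L)$. This defines the action of $\Comm(X)$ on $\wt S$. Its image $\Lambda$ contains and commensurates $\pi_1(S)$. It preserves $\wt V$ because $X_1^+\to X^+\times_SS_1$ is \'etale and surjective.

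Park's theorem \cite{Par22} says that if $U\to V$ is a smooth projective morphism of smooth quasi-projective varieties with connected fibers, whose general fiber $F$ satisfies $\kappa(F)\ge0$ and $\bar\kappa(U)=\kappa(F)+\dim V$, then $V$ has log general type. This applies to $U=f^{-1}(V)$, since $\kappa(F)=0$ and $\dim V=\kappa(X)\le\bar\kappa(U)\le\dim V$ by easy addition.

It remains to construct $h$ and $\mu$, for which we follow Song and Tian \cite{ST12}. A local frame $s$ of $L$ is an $m$-canonical form on an open subset of $X^+$. A metric $h$ on $L$ with bounded weights thus defines a finite measure
\[ \mu_h=f_*\left(\frac{|s\wedge\bar s|^{1/m}}{|s|_h^{2/m}}\right) \]
on $S$, independently of the frame. Let $h_0$ be smooth with K\"ahler curvature form $\omega_0$. Then $\mu_{h_0}$ has positive continuous density on a Zariski open set. On a resolution of $S$ its density is in $L^p$ for some $p>1$, because it is dominated by the direct image of a smooth volume form \cite[\S3]{ST12}. For such a measure the equation
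\[ (\omega_0+dd^c\varphi)^{\dim S}=e^{\varphi/m}\mu_{h_0} \]
has a unique bounded $\omega_0$-plurisubharmonic solution \cite[\S4]{EGZ09}. In other words, there is a unique semipositive metric $h$ with bounded weights such that $c_1(L,h)^{\dim S}=\mu_h$. Put $\mu=\mu_h$.

On a cover $X_1$ the measure attached to $h$ is multiplied by the degree of $X_1^+\to X^+\times_SS_1$. By uniqueness, the metric attached to $X_1$ is a constant multiple of the pullback of $h$, and its Monge--Amp\`ere measure is the pullback of $\mu$. Hence $\Lambda$ preserves $h$ up to constants and preserves $\mu$.
\end{proof}

\subsection{Recognizing Kuga Varieties}

Let $\cK\to\Sigma=\Gamma\backslash D$ be a polarized abelian scheme over a Shimura variety. On $D$ it is described by a symplectic lattice $(H_\ZZ,Q)$ and a holomorphic period map $x\mapsto J_x$ to the Siegel space of $Q$-polarized complex structures on $H_\RR$.

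\begin{prop}\label{prop:kuga}
Suppose that for every $\lambda$ in a dense subgroup of $G=\Aut(D)^0$ there is $g\in\GL(H_\RR)$ with $J_{\lambda x}=gJ_xg^{-1}$ for all $x\in D$. Then $\cK$ is a Kuga variety.
\end{prop}

\begin{proof}
We can choose $g$ symplectic. Indeed, $Q(g\,\cdot,g\,\cdot)$ polarizes every $J_x$. So it equals $Q(b\,\cdot,\cdot)$, where $b$ commutes with every $J_x$ and is positive and self-adjoint for the Hodge metrics. Replace $g$ by $gb^{-1/2}$.

The pairs $(\lambda,g)\in G\times\Sp(H_\RR)$ satisfying $J_{\lambda x}=gJ_xg^{-1}$ form a closed subgroup. Its projection to $G$ is proper with dense image, hence surjective. By Levi's theorem there is a homomorphism $\rho:\fg\to\mathfrak{sp}(H_\RR)$ for which the period map is equivariant. Let $\fg=\fk\oplus\fp$ and $\mathfrak{sp}(H_\RR)=\fk'\oplus\fp'$ be the Cartan decompositions at a point and at its image. Then $\rho(\fk)\subset\fk'$, and it suffices to prove $\rho(\fp)\subset\fp'$.

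Let $v\in\fp^+$ be a root vector, normalized so that $t=[v,\bar v]$ satisfies $[t,v]=2v$. Since the period map is holomorphic, $\rho(v)=A+B$ with $A\in\fp'^+$ and $B\in\fk'_\CC$. Taking adjoints for the Hodge metric, we have $\rho(\bar v)=A^*-B^*$. The $\fp'^+$-component of $\rho(t)$ vanishes, so
\[ [A,B^*]=0,\qquad \rho(t)=[A,A^*]-[B,B^*] . \]
The $\fk'_\CC$-component of the relation $[\rho(t),\rho(v)]=2\rho(v)$ is $[\rho(t),B]=2B$. Therefore
\[ 2\|B\|^2=\tr\big(\rho(t)[B,B^*]\big)=-\|[A,B]\|^2-\|[B,B^*]\|^2 , \]
where the last equality uses the Jacobi identity and $[A^*,B]=0$. So $B=0$, as required.
\end{proof}

The converse is the usual construction of Hecke correspondences.

\begin{prop}\label{prop:converse}
A Kuga variety has no core.
\end{prop}

\begin{proof}
A rational function invariant under multiplication by $2$ is constant on the general fiber, since pullback multiplies the numerical class of its polar divisor by $4$. So it suffices to lift a dense subgroup of $\Aut(D)^0$ to $\Comm(\cK)$.

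Write $D=D_1\times D_2$, where the period map factors through a totally geodesic embedding of $D_1$. The monodromy is discrete, so the action of $\Gamma$ on $D_1$ is discrete. A finite \'etale cover of $\cK$ is therefore the product of a Kuga variety over a quotient of $D_1$ and an arithmetic quotient of $D_2$. Arithmetic lattices have dense commensurator, so we may assume $D=D_1$.

Let $\mathbf M\subset\Sp(H_\QQ)$ be the identity component of the Zariski closure of the monodromy. The identity component of the stabilizer of $D$ in $\Sp(H_\RR)$ is the almost direct product of a compact group and a semisimple group covering $\Aut(D)^0$. By Borel density, $\mathbf M(\RR)^0$ is a subgroup of it which surjects onto $\Aut(D)^0$ with compact kernel. The monodromy is cocompact, and hence commensurable with $\mathbf M(\ZZ)$. The dense subgroup $\mathbf M(\QQ)\cap\mathbf M(\RR)^0$ acts holomorphically on $\wt\cK=D\times H_\RR$ and commensurates $\pi_1(\cK)$.
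\end{proof}

We also record a standard fact.

\begin{lemma}\label{lem:torsor}
A projective torsor $T$ under an abelian scheme over a smooth variety acquires a section after a finite \'etale base change.
\end{lemma}

\begin{proof}
The generic fiber has finite order $n$ as a torsor. The pushout $T'$ of $T$ by multiplication by $n$ has a rational section, which extends by Weil's theorem. Its preimage under the finite \'etale map $T\to T'$ is finite \'etale over the base.
\end{proof}

\section{Proofs of the Classification Results}

\subsection{Nonnegative Kodaira Dimension}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective variety without a core, with $\kappa(X)\ge0$. After replacing $X$ by a finite \'etale cover, the Iitaka fibration is a smooth morphism $X\to\Sigma$ onto a Shimura variety. Its relative Albanese map is a surjection with connected fibers $a:X\to\cK$ onto a Kuga variety over $\Sigma$.
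\end{theorem}

\begin{proof}
Apply Theorems~\ref{thm:canonical} and~\ref{thm:splitting}. A $\Lambda$-invariant meromorphic function on $\wt S$ pulls back to a $\Comm(X)$-invariant function, and so it is constant. Hence $F$ is a point and, after a further cover, $S=\Sigma$ is a Shimura variety. The closure of $\Lambda$ is transitive on $D$ and preserves $\wt V$, so $V=\Sigma$. Since $\Sigma$ contains no rational curve, $X\rat\Sigma$ is a morphism. It is smooth because its composition with the surjection $X^+\to X$ is smooth.

By Kawamata \cite{Kaw81}, the Albanese map of a smooth projective variety of Kodaira dimension zero is surjective with connected fibers. The irregularities of the Iitaka fibers of the finite \'etale covers of $X$ are thus bounded. Pass to a cover for which this irregularity is maximal. By Lemma~\ref{lem:torsor}, we may assume that the relative Albanese torsor is an abelian scheme $\cK\to\Sigma$. The map $a:X\to\cK$ is surjective with connected fibers.

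For any further cover $X_1$, with Iitaka fibration $f_1:X_1\to\Sigma_1$, maximality shows that $R^1f_{1*}\QQ$ is the pullback of the variation of Hodge structure of $\cK$. An isomorphism $X_1\cong X_2$ therefore identifies the two pullbacks of this variation. Proposition~\ref{prop:kuga}, applied to $\Lambda\cap\Aut(D)^0$, shows that $\cK$ is a Kuga variety.
\end{proof}

\subsection{Semiample Canonical Bundle}

We use the following case of \cite[Theorem~2.1]{Chu24}. Let $X\to\Sigma$ be a smooth projective morphism with connected fibers of numerically trivial canonical class, and let $a:X\to\cK$ be a surjective $\Sigma$-morphism to a polarized abelian scheme. Let $\cW$ be the preimage of the zero section. Then there is an isogeny $\cK'\to\cK$ such that
\begin{equation}\label{eq:church}
X\times_{\cK}\cK'\cong\cW\times_\Sigma\cK' .
\end{equation}

\begin{theorem}\label{thm:minimal}
A smooth projective variety $X$ with $K_X$ semiample has no core if and only if it has a finite \'etale cover $\cK\times Z$, where $\cK$ is a Kuga variety, $Z$ is simply connected, $K_Z\sim0$, and $\CC(Z)^{\Aut(Z)}=\CC$.
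\end{theorem}

\begin{proof}
Such a product has no core by Proposition~\ref{prop:converse}. Conversely, assume that $X$ has no core, and take $X\to\cK\to\Sigma$ as in the proof of Theorem~\ref{thm:main}, with fibers of maximal irregularity.

A fiber $X_s$ has torsion canonical bundle. By the Beauville--Bogomolov theorem \cite{Bea83}, its universal cover is $\CC^g\times Z_s$ with $Z_s$ projective and $K_{Z_s}\sim0$, and $\pi_1(X_s)$ has a characteristic subgroup $M\cong\ZZ^{2g}$ of finite index. Since $\Sigma$ is aspherical, $\pi_1(X_s)$ is a normal subgroup of $\pi_1(X)$. Consider the cover of $X$ given by the elements acting trivially on $M/3M$. By Minkowski's lemma $M$ is central in the fundamental group of its fiber, so this fiber has irregularity $g$. By maximality $q(X_s)=g$. The Albanese map of $X_s$ is a fiber bundle, and its fibers consequently have finite fundamental group. Using \eqref{eq:church}, we may assume that
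\[ X=\cW\times_\Sigma\cK , \]
where $\cW\to\Sigma$ is smooth and projective and its fibers have universal covers $Z_s$.

We show that $\cW\to\Sigma$ is isotrivial. Put $n=\dim Z_s$ and $H=H^n(\wt X,\ZZ)/\text{torsion}$. For $x\in D$, restriction identifies $H$ with $H^n(Z_x,\ZZ)/\text{torsion}$. This defines a polarizable variation of Hodge structure on $X$, with Weil operators $C_x$. An element of $\Comm(X)$ lying over $\lambda\in\Lambda$ maps the maximal compact subvarieties of $\CC^g\times Z_x$ to those of $\CC^g\times Z_{\lambda x}$. So $\Comm(X)$ acts on the lattice $H$, carrying $C_x$ to $C_{\lambda x}$.

Let $\fh\subset\operatorname{End}(H_\QQ)$ be the Lie algebra of the Zariski closure of the monodromy. It is semisimple, and each $\Ad C_x$ restricts to a Cartan involution of $\fh_\RR$ \cite{And92}. Thus $q_x(v)=-\beta(v,\Ad(C_x)v)$ is positive definite, where $\beta$ is the Killing form of $\fh$. The group $\Comm(X)$ normalizes $\fh$ because it commensurates $\pi_1(X)$, and it preserves the lattice $\fh_\ZZ=\fh\cap\operatorname{End}(H)$. The continuous map $x\mapsto q_x$ therefore sends a dense $\Lambda$-orbit into a single $\GL(\fh_\ZZ)$-orbit of positive definite forms. Such an orbit is closed and discrete, so $q_x$ is constant. Then $\pi_1(X)$ acts on $\fh_\ZZ$ through a finite group. Hence $\fh$ is abelian, and $\fh=0$.

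The monodromy is thus finite, and the Hodge structures on $H$ do not depend on $x$, by the theorem of the fixed part. As $K_{Z_x}$ is trivial, the infinitesimal Torelli theorem shows that the Kodaira--Spencer map of the family $Z_x$ vanishes. The same holds for its finite \'etale quotient $\cW\to\Sigma$. The fibers have no vector fields, so $\cW$ is a flat bundle. Its monodromy preserves an ample class and is therefore finite. After a finite \'etale base change $\cW$ is a product, and passing to the universal cover of its fiber gives $X=\cK\times Z$.

Finally, $\wt\cK$ has no compact subvariety of positive dimension and $\Aut(Z)$ is discrete. So every automorphism of $\wt\cK\times Z$ is a product of automorphisms of the factors. An $\Aut(Z)$-invariant rational function is then $\Comm(X)$-invariant, and hence constant.
\end{proof}

\section{Extension to Negative Kodaira Dimension}

When $\kappa(X)=-\infty$, we replace the Iitaka fibration by a Shafarevich map. For a representation $\rho:\pi_1(X)\to\GL_N(\CC)$, Campana \cite{Cam94} and Koll\'ar \cite{Kol93} construct a dominant map $X\rat\Sh_\rho(X)$ with connected fibers. It contracts a subvariety through a very general point exactly when $\rho$ has finite image on a resolution of that subvariety. One calls $\rho$ \emph{generically large} if this map is birational.

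We need the theorem of Campana, Claudon and Eyssidieux \cite{CCE15}: a smooth projective variety with a generically large linear representation has a finite \'etale cover birational to a smooth family of abelian varieties over a smooth projective variety of general type. By Lemma~\ref{lem:torsor} this family may be taken to be an abelian scheme.

\begin{theorem}\label{thm:linear}
Let $X$ be a smooth projective variety without a core. After replacing $X$ by a finite \'etale cover, there is a surjective morphism with connected fibers $a:X\to\cK$ to a Kuga variety $\cK\to\Sigma$ such that $X\to\Sigma$ is smooth and every linear representation of $\pi_1(X)$ factors through $a_*$ on a subgroup of finite index. If $X$ has a generically large linear representation, then $a$ is birational.
\end{theorem}

\begin{proof}
Among all finite \'etale covers and all their linear representations, choose $X$ and $\rho$ with $\dim\Sh_\rho(X)$ maximal. By Selberg's lemma we may assume that the image of $\rho$ is torsion-free. If $\rho'$ is a representation on a further cover $X_1$, maximality makes $\Sh_{\rho\oplus\rho'}(X_1)\rat\Sh_\rho(X_1)$ birational. So the Shafarevich map of every $\rho'$ factors through that of $\rho$. In particular, $X_1\rat\Sh_\rho(X_1)$ depends only on $X_1$. It is the Stein factorization of $X_1\rat\Sh_\rho(X)$.

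A representation with torsion-free image which is finite on the general fiber of a fibration factors through the fundamental group of a smooth model of the base. Indeed, it kills the fiber, and the loops around the discriminant have finite order, as in the proof of Lemma~\ref{lem:tower}. Thus $\rho$ descends to a generically large representation on $\Sh_\rho(X)$. By Lemma~\ref{lem:tower} and \cite{CCH23replacement}, we may assume that $\Sh_\rho(X)$ is an abelian scheme $A\to Y$ over a smooth projective variety of general type, and that every $\Sh_\rho(X_1)$ is birational to a finite \'etale cover $A_1$ of $A$.

In the Stein factorization $A_1\to Y_1\to Y$, the second map is \'etale. The first is the Iitaka fibration, because $K_{A_1}$ is the pullback of the sum of $K_Y$ and the nef determinant of the Hodge bundle. An isomorphism $X_1\cong X_2$ therefore induces birational maps $A_1\rat A_2$ and $Y_1\rat Y_2$, and the first is an isomorphism on general fibers. Let $S$ be the canonical model of $Y$. We obtain an isomorphism $S_1\cong S_2$ of \'etale covers of $S$. Let $\Lambda\subset\Aut(\wt S)$ be generated by the lifts of all these isomorphisms.

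Theorem~\ref{thm:splitting} applies with $V$ the smooth locus of $S$, with $L$ a Cartier multiple of $K_S$, and with $h$ and $\mu$ given by the singular K\"ahler--Einstein metric \cite{EGZ09}. These are invariant by uniqueness. Since $X$ has no core, $S$ is a Shimura variety $\Sigma$ after a further cover, and the closure of $\Lambda$ contains $\Aut(D)^0$.

The map $Y\to\Sigma$ is a birational morphism, since $\Sigma$ has no rational curves. The period map of $A$ is constant on the compact fibers of $\wt Y\to D$, so $A$ is the pullback of an abelian scheme $\cK\to\Sigma$. The maps $A_1\rat A_2$ identify its rational variations of Hodge structure over a dense open set, and hence everywhere. By Proposition~\ref{prop:kuga}, $\cK$ is a Kuga variety. It contains no rational curve, so $a:X\rat\cK$ is a morphism. The critical values of $\wt X\to D$ form a proper closed $\Lambda$-invariant subset of $D$, which must be empty.

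Every linear representation has finite image on the general fiber of $a$. On a cover where its image is torsion-free, it therefore factors through the corresponding \'etale cover of $\cK$. If the representation is generically large, the general fiber of $a$ is a point.
\end{proof}

\end{document}
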